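\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\Z}{{\mathbb Z}}
\nc{\R}{{\mathbb R}}
\nc{\C}{{\mathbb C}}
\nc{\pone}{{\mathbb P}^1}
\nc{\pa}{\partial}
\nc{\al}{\alpha}
\nc{\la}{\lambda}
\nc{\ga}{\gamma}
\nc{\si}{\sigma}
\nc{\ze}{\zeta}
\nc{\ep}{\epsilon}
\nc{\g}{{\mathfrak g}}
\nc{\h}{{\mathfrak h}}
\nc{\n}{{\mathfrak n}}
\nc{\mm}{{\mathfrak m}}
\nc{\chal}{\check{\al}}
\nc{\com}{\check{\omega}}
\nc{\LG}{{}^L G}
\nc{\cA}{{\mathcal A}}
\nc{\cB}{{\mathcal B}}
\nc{\cF}{{\mathcal F}}
\nc{\bu}{{\mathbf u}}
\nc{\by}{{\mathbf y}}
\nc{\Op}{\on{Op}}
\nc{\lead}{\on{lead}}
\nc{\im}{\on{Im}}
\nc{\lan}{\langle}
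\nc{\ran}{\rangle}

\begin{document}

\title[Total positivity of opers and the Bethe Ansatz]{Total positivity
of opers on the projective line and completeness of the generalized
Bethe Ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

\subsection{}

Let $\g$ be a simple complex Lie algebra of rank $\ell$, let $\LG$ be
the adjoint group of its Langlands dual, and let $\cB$ be the flag
manifold of $\LG$. Fix distinct complex numbers $z_1,\ldots,z_N$ and
dominant integral weights $\la_1,\ldots,\la_N,\mu$. Denote by $S$ the
space of singular vectors of weight $\mu$ in the tensor product
$V_{\la_1}\otimes\ldots\otimes V_{\la_N}$ of irreducible modules. The
Gaudin hamiltonians
$$
\Xi_i=\sum_{j\neq i}\frac{\Omega^{(ij)}}{z_i-z_j},
$$
where $\Omega$ is the Casimir tensor, belong to a large commutative
algebra $\cA$ acting on $S$, the Gaudin algebra of \cite{FFR}.

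Let $\Op$ be the set of $\LG$--opers on $\pone$ that have trivial
monodromy and regular singularities at $z_1,\ldots,z_N,\infty$, with
residues given by $\la_1,\ldots,\la_N,-w_0(\mu)$. The first main theorem
of Frenkel's paper \cite{F1} embeds the spectrum of $\cA$ on $S$ into
$\Op$. This embedding is a bijection, by \cite{MTV} in type $A$ and by
Rybnikov's theorem \cite{R} in general.

\subsection{}

Since $\tau\in\Op$ has no monodromy, its Borel reduction is a map
$\phi_\tau:\pone\to\cB$. The second main theorem of \cite{F1} identifies
the solutions of the Bethe Ansatz equations that belong to $\tau$ with
the open dense set $\cB_\tau$ of flags $p$ such that
\begin{itemize}
\item[(1)] $p$ is in generic position with
$\phi_\tau(z_1),\ldots,\phi_\tau(z_N)$;
\item[(2)] for every other $x\in\C$ the relative position of $p$ and
$\phi_\tau(x)$ has codimension at most one.
\end{itemize}
The flag responsible for an eigenvector in $S$ is $p=\phi_\tau(\infty)$.
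It is the smallest Schubert cell, so the density of $\cB_\tau$ says
nothing about it. In fact it may violate (2) for all values of the $z_i$
\cite{MV}, and so the ordinary Bethe Ansatz is not complete.

At the end of \cite[Sect.~4.5]{F1} Frenkel conjectured what should be
true instead. For generic $z_i$ the flag $\phi_\tau(\infty)$ should
always satisfy (1), and the generalized Bethe vectors, whose construction
does not need (2), should be non-zero and form an eigenbasis. We prove
this conjecture.

\bigskip

\noindent{\bf Theorem 1.} {\em For any $\g$ and any dominant integral
weights there is an explicit non-zero regular function
$D(z_1,\ldots,z_N)$ with the following property. If $D\neq0$, then for
every $\tau\in\Op$ the flag $\phi_\tau(\infty)$ satisfies {\rm(1)}, and
the generalized Bethe vector of $\tau$ is a non-zero eigenvector of $\cA$
in $S$ with eigenvalue $\tau$. For generic $z_i$, and for all $z_i$ if
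$N=2$, these vectors form a basis of $S$.}

\bigskip

We also determine, for all $z_i$, exactly which Schubert cells meet
$\cB_\tau$ (Theorem~\ref{cells}).

Theorem 1 is not a formal consequence of genericity, since for $N=2$
there are no moduli at all. We deduce it from a positivity property of
opers.

\bigskip

\noindent{\bf Theorem 2.} {\em Let $z_1,\ldots,z_N$ be real, let
$\tau\in\Op$, and let $I\subset\R\pone$ be a closed arc between two
consecutive points of $\{z_1,\ldots,z_N,\infty\}$. Then $\phi_\tau(x)$
and $\phi_\tau(x')$ are in generic position for all $x\neq x'$ in $I$,
including the endpoints. Moreover, the curve $\phi_\tau|_I$ is totally
positive in the sense of Lusztig.}

\bigskip

The definition of a totally positive curve is recalled in
Section~\ref{tp}. Remark~\ref{sharp} shows that the endpoints have to be
consecutive, and that $D$ may vanish at real points.

\subsection{}

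The link between flags and linear algebra is a closed formula for the
polynomials $y_1,\ldots,y_\ell$ whose zeros are the Bethe roots of
$\tau$. The flags $\phi_\tau(x)$ and $\phi_\tau(\infty)$ are in generic
position exactly when all $y_k(x)$ are non-zero. We show in
Theorem~\ref{formula} that $y_k(x)$ is the eigenvalue of a product of
explicit ${\mathfrak{sl}}_2$ operators, one for each wall crossed when an
alcove is translated by the $k$th fundamental coweight. The $y_k$
determine $\tau$, so this makes the embedding of \cite{F1} explicit.

For real data the symmetry of the set of walls about the midpoint of the
translation writes this product, up to a positive factor, as a Hermitian
square. It remains to prove that the square is non-degenerate, and this
is done in Section~\ref{pos}.

\subsection{}

In type $A$, Theorem 2 is essentially Eremenko's disconjugacy conjecture
\cite{E}, proved by Karp and Purbhoo \cite{KP} using the group algebra of
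the symmetric group. Types $B$, $C$ and $G_2$ can be reduced to type $A$,
because their opers are scalar differential operators. There is no such
reduction in types $D$, $E$ and $F_4$. Our proof covers all types and
does not use \cite{KP}. Varchenko \cite{V} proved that ordinary Bethe
vectors attached to isolated solutions are non-zero. This applies to
those $\tau$ for which $\phi_\tau(\infty)$ satisfies both (1) and (2).

Our alcove operators are, up to normalization, the dynamical difference
operators of Tarasov--Varchenko \cite{TV} and Etingof--Varchenko
\cite{EV} with step zero. Proposition~\ref{commute} is a limit of their
compatibility theorem, and the relation with extremal projectors used in
Proposition~\ref{Pi} is also known \cite{Kh}. We include short proofs of
both. For ${\mathfrak{sl}}_n$ the eigenvalues on ordinary Bethe vectors
are the quasiclassical limit of a theorem of Markov and Varchenko
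\cite{MaV}. For ${\mathfrak{sl}}_2$ an operator with eigenvalues $y_1(x)$
appears in \cite{EFK} as a Hecke operator.

\subsection{Plan of the paper.}

Section~\ref{prelim} collects the known results that we use and realizes
the $y_k$ inside the Gaudin algebra. In Section~\ref{alcoves} we define
the alcove operators and compute their eigenvalues. Theorem 2 is proved
in Section~\ref{pos}. In Section~\ref{ba} we construct the generalized
Bethe vectors, prove Theorem 1, and describe the Schubert cells that meet
$\cB_\tau$.

\section{Miura opers and the Gaudin model}\label{prelim}

We denote by $\al_k$, $\chal_k$, $\com_k$ the simple roots, simple
coroots and fundamental coweights of $\g$, and put
$\si\cdot\la=\si(\la+\rho)-\rho$ for $\si$ in the Weyl group $W$. For each
root $\al>0$ we fix an ${\mathfrak{sl}}_2$--triple $e_\al,\chal,f_\al$,
with $e_\al$ and $f_\al$ adjoint for the contravariant Hermitian forms.
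We write $f_k=f_{\al_k}$, denote Verma modules by $M_\la$, and set
$$
\beta=\sum_i\la_i-\mu=\sum_k\beta_k\al_k,\qquad |\beta|=\sum_k\beta_k .
$$
We may assume that all $\beta_k\in\Z_{\geq0}$.

\subsection{Miura opers}\label{miura}

We recall some facts from \cite[Sect.~3]{F1}. Let $\tau\in\Op$. Each
$p\in\cB$ gives a horizontal Borel reduction of $\tau$. This presents
$\tau$ as the Miura transform $\pa_t+p_{-1}+\bu^p(t)$ of a rational
function
\begin{equation}\label{u}
\bu^p(t)=-\sum_i\frac{\la_i}{t-z_i}
+\sum_k\al_k\,\frac{d}{dt}\log y^p_k(t).
\end{equation}
Here $y_k^p$ is a polynomial. It is the pairing of the $k$th Pl\"ucker
vectors of $p$ and $\phi_\tau(t)$, so it has bounded degree and, up to a
scalar, depends holomorphically on $p$.

Put $\la_x=\la_i$ if $x=z_i$, and $\la_x=0$ for other $x\in\C$. The
residue of $\bu^p$ at $x$ is $-\si_x(p)\cdot\la_x$, where $\si_x(p)\in W$
is the relative position of $p$ and $\phi_\tau(x)$. This position has
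codimension $l(\si_x(p))$, so the generic one is $\si_x(p)=1$. At
infinity $\bu^p\sim-(\si\cdot\mu)/t$ for some $\si\in W$. The flags with a
given $\si$ form a Schubert cell $C_\si$ of dimension $l(\si)$, and
$C_1=\{\phi_\tau(\infty)\}$.

For $p=\phi_\tau(\infty)$ we write $\bu$ and $y_k$, and take $y_k$ monic.
Its degree is $\beta_k$, and for $x\in\C$
\begin{equation}\label{crit}
\phi_\tau(x),\ \phi_\tau(\infty)\ \text{are in generic position}
\iff y_k(x)\neq0\ \text{for all }k .
\end{equation}
For $p\in\cB_\tau$ the zeros $w_j$ of $\prod_ky^p_k$ are distinct and
differ from the $z_i$. If $w_j$ is a zero of $y^p_{k_j}$, they satisfy
the Bethe Ansatz equations
\begin{equation}\label{bae}
\sum_i\frac{\lan\la_i,\chal_{k_j}\ran}{w_j-z_i}
-\sum_{s\neq j}\frac{\lan\al_{k_s},\chal_{k_j}\ran}{w_j-w_s}=0 .
\end{equation}

\subsection{The Gaudin algebra}

The algebra $\cA\subset U(\g)^{\otimes N}$ commutes with the diagonal
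$\g$ and contains the center of the diagonal $U(\g)$. It is the algebra
of functions on the space of all opers with regular singularities at the
$z_i$ and $\infty$. The coefficients of an oper, as elements of $\cA$,
depend regularly on the $z_i$, and a point carrying the trivial module
may be omitted. See \cite{FFR,F2,R}. We use the following two theorems.

\begin{thm}[\cite{F1,R}]\label{FR}
The spectrum of $\cA$ on $S$ is $\Op$. For real $z_i$, and hence for
generic $z_i$, the action is diagonalizable with simple spectrum.
\end{thm}

\begin{thm}[\cite{FFR,RV}]\label{FFR}
Let the $\la_i\in\h^*$ be arbitrary. Let $w_1,\ldots,w_{|\beta|}$ be
distinct points, different from the $z_i$, that satisfy \eqref{bae}. Then
\begin{equation}\label{bv}
\Psi(w)=\sum\ \bigotimes_{i}
\frac{f_{k_{j_1}}\cdots f_{k_{j_r}}v_{\la_i}}
{(w_{j_1}-w_{j_2})\cdots(w_{j_r}-z_i)}
\end{equation}
is a singular vector of $\bigotimes_iM_{\la_i}$. The sum is over all ways
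to distribute the indices into ordered lists $(j_1,\ldots,j_r)$, one for
each $i$. The algebra $\cA$ acts on $\Psi(w)$ by the Miura transform of
$-\sum_i\la_i/(t-z_i)+\sum_j\al_{k_j}/(t-w_j)$.
\end{thm}

We shall vary the $\la_i$ with $\beta$ fixed. The subspace of weight
$\mu$ in $\bigotimes M_{\la_i}$ is then a fixed subspace of
$U(\n_-)^{\otimes N}$. Call the $\la_i$ {\em large} if they are integral,
all $\lan\la_i,\chal_k\ran\geq|\beta|$, and $\mu$ is dominant. Large
weights are Zariski dense, and for them $\bigotimes M_{\la_i}$ and
$\bigotimes V_{\la_i}$ agree in all weights $\geq\mu$.

\subsection{The extremal projector}

Put $m_\al=\lan\mu+\rho,\chal\ran$. Call $\mu\in\h^*$ {\em admissible} if
no $m_\al$ with $\al>0$ is a negative integer. Define
\begin{equation}\label{B}
B(e,f;m)=\sum_{r\geq0}\frac{(-1)^r\,f^re^r}{r!\,(m+1)\cdots(m+r)} .
\end{equation}
Consider a weight module with weights bounded above, and let $\mu$ be
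admissible. By \cite{AST,Zh}, the product of the $B(e_\al,f_\al;m_\al)$,
in any convex order of the positive roots, acts on its subspace of weight
$\mu$ as the projector $P$ onto the singular vectors along the image of
$\n_-$. In particular, a surjection of such modules is surjective on
singular vectors of weight $\mu$. The same holds for reductive Lie
algebras.

\subsection{The polynomials $y_k$ as operators}

Write the canonical form of an oper at infinity as
$$
\pa_t+p_{-1}+\sum_{r=1}^\ell\sum_{j\geq0}v_{r,j}\,t^{-d_r-1-j}\,p_r ,
$$
where the $d_r$ are the exponents. Suppose that it is the Miura transform
of $\bu=-\mu/t+\sum_{j\geq1}u_jt^{-j-1}$. By homogeneity, for $j\geq1$,
$$
(v_{r,j})_r=L_j(\mu)u_j+
(\text{a polynomial in }\mu,u_1,\ldots,u_{j-1}),
$$
where $L_j(\mu)$ is a square matrix, polynomial in $\mu$.

This matrix is invertible if $\mu$ is admissible. Indeed, a non-zero
vector in its kernel comes from a non-zero infinitesimal gauge
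transformation $\sum_{\al>0}x_{\chal}\,t^{-j-\lan\rho,\chal\ran}$, with
$x_{\chal}$ in the root spaces of ${}^L\g$, whose commutator with
$\pa_t+p_{-1}-\mu/t$ lies in the Cartan subalgebra. A non-zero component
of maximal height then gives $j+m_\al=0$.

We may therefore solve for the $u_j$ and regard them as elements of
$\cA$. Formula \eqref{u} then defines series
$$
\by_k(t)=t^{\beta_k}\bigl(1+O(t^{-1})\bigr)\in\cA((t^{-1})).
$$
Their coefficients are rational in the $\la_i$ and $z_i$, and regular
when $\mu$ is admissible and the $z_i$ are distinct. For dominant
integral weights the value of $\by_k$ at $\tau\in\Op$ is $y_k$.

\begin{lem}\label{poly}
For any $\la_i\in\h^*$ with $\mu$ admissible, $\by_k(t)$ acts on the
singular vectors of weight $\mu$ in $\bigotimes M_{\la_i}$ as a
polynomial in $t$.
\end{lem}

\begin{proof}
By Theorem~\ref{FR}, the coefficients of negative powers of $t$ in
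$\by_k(t)P$ vanish for large $\la_i$ and real $z_i$. So they vanish
identically.
\end{proof}

\begin{lem}\label{sep}
Let the weights be dominant integral, and let $\tau\in\Op$ satisfy
$y_k(z_i)\neq0$ for all $i,k$. Then a non-zero vector of weight $\mu$ in
$\bigotimes M_{\la_i}$ on which $\cA$ acts by $\tau$ is singular, and its
image in $\bigotimes V_{\la_i}$ is non-zero.
\end{lem}

\begin{proof}
Since $\tau$ occurs in $S$, the center of the diagonal $U(\g)$ acts on
the vector as it does on $V_\mu$. As $\mu$ is dominant, the vector is
singular.

The kernel of $\bigotimes M_{\la_i}\to\bigotimes V_{\la_i}$ is the sum of
the submodules obtained by replacing one $M_{\la_i}$ with some
$M_{s_k\cdot\la_i}$. If the vector lies in this kernel, then $\tau$ is an
eigenvalue on the singular vectors of weight $\mu$ of one such submodule.
The series $\bu$ depends only on $\tau$ and $\mu$. By Lemma~\ref{poly}
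for that submodule, the residue of $\bu$ at $z_i$ is $-s_k\cdot\la_i$ plus
a non-negative combination of simple roots. But this residue is $-\la_i$,
a contradiction.
\end{proof}

\section{Alcove operators}\label{alcoves}

In this section one point is singled out, and we number the points
$z_0,\ldots,z_n$. Any point of $\C$ can serve as $z_0$, since an unmarked
point may be given the weight $0$. We put
$$
\la=\la_0,\qquad \nu=\mu-\la,\qquad \ze_a=z_0-z_a\quad(1\leq a\leq n),
$$
and assume that $\mu$ is admissible. Let $V$ be
$\bigotimes_{a\geq1}V_{\la_a}$ or $\bigotimes_{a\geq1}M_{\la_a}$, and let
$U\subset V$ be the subspace of weight $\nu$. For a vector $\Psi$ in
$V_\la\otimes V$ or $M_\la\otimes V$, let $\lead\Psi\in V$ be the
coefficient of the highest weight vector $v_\la$.

\subsection{Definition}

The walls $\lan\al,\xi\ran=j$, with $\al>0$ and $j\in\Z$, cut $\h_\R$ into
alcoves. For an alcove $A$ put $n_\al(A)=\lceil\lan\al,\xi\ran\rceil$,
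$\xi\in A$. Write $A\leq A'$ if $n_\al(A)\leq n_\al(A')$ for all $\al>0$.
For any $\xi\in\h_\R$ let $\xi^\pm$ be the alcove containing
$\xi\pm\ep\check\rho$ for small $\ep>0$, where $\check\rho=\sum_k\com_k$.

Fix logarithms of the $\ze_a$. Let $Z^\xi$ multiply a tensor product of
vectors of weights $\la_a-\ga_a$ by $\prod_a\ze_a^{\lan\ga_a,\xi\ran}$. To
the wall $(\al,j)$ we attach the following operator on $U$:
$$
B_{\al,j}=B\Bigl(\sum_a\ze_a^{-j}e_\al^{(a)},\
\sum_a\ze_a^{j}f_\al^{(a)};\ m_\al\Bigr).
$$
Thus $B_{\al,j}=Z^\xi B_{\al,0}Z^{-\xi}$ for $\xi$ on the wall. For
$A\leq A'$ choose a minimal gallery from $A$ to $A'$. Let $T(A,A')$ be the
product, from left to right, of the operators of the walls that it
crosses. For a dominant integral coweight $\eta$ put
$$
Q^A_\eta=T(A,A+\eta)Z^\eta,\qquad Q_k=Q_{\com_k}^{0^-}.
$$

For $\xi\in\h_\R$ let $\g_\xi\supset\h$ be the reductive subalgebra whose
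roots are the $\al$ with $\lan\al,\xi\ran\in\Z$. Its positive roots are
those positive for $\g$.

\begin{prop}\label{Pi}
Let all weights be dominant integral and $V=\bigotimes V_{\la_a}$.

{\rm(a)} For every minimal gallery,
$T(\xi^-,\xi^+)=Z^\xi\Pi_\xi Z^{-\xi}$. Here $\Pi_\xi$ is a positive
semi-definite operator, independent of the gallery, with image
$$
K_\xi=\{v\in U\mid e_\ga^{\lan\la+\rho,\check\ga\ran}v=0\text{ for all
simple roots $\ga$ of }\g_\xi\}.
$$

{\rm(b)} The map $\lead:S\to K_0$ is an isomorphism, and
$K_0\subset K_\xi$ for all $\xi$.

{\rm(c)} $T(A,A')$ does not depend on the gallery. For $A\leq A'\leq A''$
we have $T(A,A')T(A',A'')=T(A,A'')$.
\end{prop}

\begin{proof}
First let $\xi=0$. The gallery gives a convex order $\ga_1,\ldots,\ga_r$
of the positive roots. The span $\mm_s$ of
$e_{\ga_1},\ldots,e_{\ga_s},f_{\ga_{s+1}},\ldots,f_{\ga_r}$ is a Weyl
conjugate of $\n_-$. Put $E_s=U(\mm_s)v_\la\subset V_\la$. By the PBW
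theorem $E_r=\C v_\la$ and $E_s\subset E_{s-1}$. The space $e_{\ga_s}E_s$
lies in $E_s$, and it has no component along $v_\la$, because the roots of
$\mm_s$ lie in an open half-space.

Hence the $s$th factor of $P$ maps the vectors of weight $\mu$ in
$E_s\otimes V$ into $E_{s-1}\otimes V$, and acts on their leading
coefficients as $B_{\ga_s,0}$. Therefore
$$
T(0^-,0^+)v=\lead P(v_\la\otimes v).
$$
The maps $\lead$ and $v\mapsto v_\la\otimes v$ are adjoint, and $P$ is the
orthogonal projector onto $S$. So this operator is positive
semi-definite, with image $\lead S$. By \cite{PRV}, $\lead$ is an
isomorphism of $S$ onto $K_0$.

For general $\xi$ apply the same argument to $\g_\xi$, with the dominant
weights $\la+\rho-\rho_\xi$ and $\mu+\rho-\rho_\xi$. Here $\rho_\xi$ is the
half-sum of the positive roots of $\g_\xi$. This proves (a).

For $\Psi\in S$ and $\ga>0$ we have
$e_\ga^r\lead\Psi=\pm\lead\bigl((e_\ga^r\otimes1)\Psi\bigr)$. This
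vanishes for $r>\lan\la,\check\ga\ran$, because then $\la-r\ga$ is not a
weight of $V_\la$. Since $\lan\rho,\check\ga\ran\geq1$, we get (b).

Two minimal galleries are related by braid moves around faces of
codimension two. Let $\xi$ be a generic point of such a face. All walls
are crossed upwards, so the move replaces one gallery from $\xi^-$ to
$\xi^+$ by another. By (a) it preserves the product. Finally, a
concatenation of upward galleries crosses no wall twice, so it is
minimal.
\end{proof}

\subsection{Commutation with the Gaudin hamiltonians}

Write
$$
\Omega=\Omega_\h+\sum_{\al>0}d_\al(e_\al\otimes f_\al+f_\al\otimes e_\al),
\qquad d_\al=(\al,\al)/2 .
$$
Put $\theta=(\la+\mu)/2+\rho$, viewed in $\h$ by means of the invariant
form. For an alcove $A$, with $n_\al=n_\al(A)$, define
$H^A_a=\theta^{(a)}+\sum_{b\neq 0,a}r^A_{ab}$, where
\begin{multline*}
r^A_{ab}=\frac{\ze_a+\ze_b}{2(\ze_a-\ze_b)}\,\Omega_\h^{(ab)}\\
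+\sum_{\al>0}d_\al\,
\frac{\ze_a(\ze_b/\ze_a)^{n_\al}e_\al^{(a)}f_\al^{(b)}
+\ze_b(\ze_a/\ze_b)^{n_\al}f_\al^{(a)}e_\al^{(b)}}{\ze_a-\ze_b}.
\end{multline*}
Clearly $H^{A+\eta}_a=Z^\eta H^A_aZ^{-\eta}$ for integral coweights $\eta$.

If $\Psi$ is singular of weight $\mu$, then
\begin{equation}\label{trig}
\lead\bigl((z_a-z_0)\Xi_a\Psi\bigr)
=\bigl(H_a^{0^-}-\tfrac12(\la_a,\la_a+2\rho)\bigr)\lead\Psi .
\end{equation}
To see this, use $\lead\circ f_\al^{(0)}=0$ and
$e^{(0)}_\al\Psi=-\sum_{b\geq1}e_\al^{(b)}\Psi$, and express
$\sum_\al d_\al f^{(a)}_\al e^{(a)}_\al$ through the Casimir operator of
the $a$th factor.

\begin{prop}\label{commute}
If $A\leq A'$ are separated by the single wall $(\al,j)$, then
$H_a^AB_{\al,j}=B_{\al,j}H_a^{A'}$. Consequently $Q_k$ commutes with all
$H_a^{0^-}$.
\end{prop}

\begin{proof}
By Zariski density we may take $V$ finite-dimensional. Put
$e^b=\ze_b^{-j}e_\al^{(b)}$, $f^b=\ze_b^{j}f_\al^{(b)}$,
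$h^b=\chal^{(b)}$, and $e=\sum e^b$, $f=\sum f^b$.

Let $\xi$ be a generic point of the common facet. It defines an
$\R/\Z$--grading of $\g$, whose component of degree zero is $\g_\xi$. The
operator $Z^{-\xi}(r^A_{ab}+r_{ab}^{A'})Z^\xi$ is a linear combination of
the components of $\Omega$ of bidegrees $(c,-c)$, $c\in\R/\Z$. Each of
these is $\g_\xi$--invariant. So $r^A_{ab}+r_{ab}^{A'}$ commutes with $e$
and $f$. Also $r^A_{ab}-r_{ab}^{A'}=d_\al(e^af^b-f^ae^b)$. Thus, up to a
common summand that commutes with $e$ and $f$,
$$
H_a^A=\tfrac{d_\al}2(\theta_\al h^a+X),\qquad
H_a^{A'}=\tfrac{d_\al}2(\theta_\al h^a-X).
$$
Here $\theta_\al=\lan\theta,\chal\ran$ and
$X=fe^a-f^ae=-\frac12[fe,h^a]$.

Put $\nu_\al=\lan\nu,\chal\ran$, so that $m_\al=\theta_\al+\nu_\al/2$. Let
$U_r$ be the part of $U$ lying in the isotypic component of highest
weight $\nu_\al+2r$ for this ${\mathfrak{sl}}_2$. On $U_r$ we have
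$fe=r(\nu_\al+r+1)$. By the Chu--Vandermonde identity, $B_{\al,j}$ acts
there by
$$
c_r=\prod_{s=1}^r\frac{\theta_\al-\nu_\al/2-s}{\theta_\al+\nu_\al/2+s}.
$$
The operator $h^a$ maps $U_r$ to $U_{r-1}\oplus U_r\oplus U_{r+1}$. The
diagonal blocks of $X$ vanish. Its blocks $U_r\to U_{r+1}$ and
$U_{r+1}\to U_r$ are those of $h^a$ multiplied by $-(\nu_\al/2+r+1)$ and
$\nu_\al/2+r+1$, respectively. In both cases the required identity reads
$$
(\theta_\al-\nu_\al/2-r-1)\,c_r=(\theta_\al+\nu_\al/2+r+1)\,c_{r+1},
$$
which is true.
\end{proof}

\subsection{The eigenvalues}

\begin{prop}\label{onshell}
Let $V=\bigotimes M_{\la_a}$ with $n\geq\max(|\beta|,2)$. Let $(w_j)$ be as
in Theorem~\ref{FFR}, and put $v=\lead\Psi(w)$. Then $v\neq0$ and
$$
Q_kv=\prod_{j:\,k_j=k}(z_0-w_j)\cdot v .
$$
\end{prop}

\begin{proof}
The substitution $t\mapsto z_0-t$ preserves \eqref{bae}, and changes
$\Psi(w)$ and the $\Xi_a$ only by signs. We work in the new coordinate.
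The points are now $0,\ze_1,\ldots,\ze_n$, and the claimed eigenvalue is
$\prod_{k_j=k}w_j$.

We test $v$ against a functional suggested by separation of variables
\cite{Sk}. Let $\chi$ be the character of $U(\n_-)^{\otimes n}\simeq V$
with $\chi(f_i^{(a)})=\chi_{i,a}$, where $\sum_a\chi_{k,a}=0$ for our fixed
$k$. The sum of $1/((w_{j_1}-w_{j_2})\cdots(w_{j_r}-\ze))$ over all
orderings of a list is $\prod_s1/(w_{j_s}-\ze)$. Hence
$$
\chi(v)=\prod_j\sum_a\frac{\chi_{k_j,a}}{w_j-\ze_a}.
$$
This is non-zero for generic such $\chi$, so $v\neq0$.

The walls in $Q_k$ are the $(\al,j)$ with $0\leq j<\lan\al,\com_k\ran$. If
$\al$ is not simple, then $\chi(f_\al^{(a)})=0$. The only other wall is
$(\al_k,0)$, and $\chi(\sum_af_k^{(a)})=0$. So $\chi\circ B_{\al,j}=\chi$
for all of them. The operator $Z^{\com_k}$ replaces $\chi_{k,a}$ by
$\ze_a\chi_{k,a}$, and
$$
\sum_a\frac{\ze_a\chi_{k,a}}{w-\ze_a}=w\sum_a\frac{\chi_{k,a}}{w-\ze_a}.
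$$
Therefore $\chi(Q_kv)=\prod_{k_j=k}w_j\cdot\chi(v)$. By \eqref{trig} and
Proposition~\ref{commute}, $v$ and $Q_kv$ lie in the same joint
eigenspace of the $H^{0^-}_a$. So the claim holds whenever this
eigenspace is a line.

Now let all of $\ze_a,w_j,\la_0,\ldots,\la_n$ vary subject to \eqref{bae}.
For fixed points these are $|\beta|$ affine-linear equations on the
weights. They are independent by Cauchy's determinant, as $n\geq|\beta|$.
So the variety of solutions is irreducible. The claim is a rational
identity on it, and having a one-dimensional eigenspace is an open
condition. It remains to find one solution with this property and with
$\mu$ admissible.

Take $\la_1,\ldots,\la_n$ regular and $\la_0=R\kappa$, where the
$(\kappa,\al_i)$ are positive and linearly independent over ${\mathbb Q}$.
Put $w_j=\ze_j+s_j/R$. After division by $R$, the equations tend as
$R\to+\infty$ to
$$
\lan\kappa,\chal_{k_j}\ran/\ze_j+\lan\la_j,\chal_{k_j}\ran/s_j=0 .
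$$
By the implicit function theorem they have a solution for large $R$. The
line $\C v$ tends to the line spanned by
$f_{k_1}^{(1)}\cdots f_{k_{|\beta|}}^{(|\beta|)}
(v_{\la_1}\otimes\ldots\otimes v_{\la_n})$. This line is a full joint
eigenspace of the operators $\kappa^{(a)}=\lim H_a^{0^-}/R$. So for large
$R$ the eigenspace containing $v$ is a line too.
\end{proof}

The vectors $\Psi(w)$ need not span $S$. To reach the other eigenvectors
we approximate degenerate opers, using additional points with small
weights.

\begin{thm}\label{formula}
For all dominant integral weights and all distinct
$z_0,\ldots,z_n\in\C$,
$$
\lead\circ\,\by_k(z_0)=Q_k\circ\lead\qquad\text{on }S.
$$
\end{thm}

\begin{proof}
It suffices to prove $\lead\circ\,\by_k(z_0)P=Q_k\circ\lead\circ P$ on the
subspace of weight $\mu$ of $\bigotimes_{a\geq0}M_{\la_a}$. Both sides are
rational in the weights and the points, and regular when $\mu$ is
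admissible. So we may assume that the weights are large and the points
real. By Theorem~\ref{FR} we then have to check the identity on the
eigenline of each $\tau\in\Op$. Note that all $y_i(z_a)\neq0$, because for
large weights $\la_a-\si\cdot\la_a\leq\beta$ forces $\si=1$.

Take an open disc $\Delta$ containing the $z_a$ and the zeros of all
$y_i$. Choose $\max(|\beta|,2)$ further points $x_b$ outside its closure.
Let $p\in\cB_\tau$ tend to $\phi_\tau(\infty)$. Then $\beta_i$ zeros of
$y_i^p$ tend to the zeros of $y_i$; let $\tilde y_i$ be the monic
polynomial with these zeros. The other zeros, bounded in number, tend to
$\infty$. Their contribution to the equation \eqref{bae} of a zero $w$ of
$\tilde y_i$ is $g_i(w)$, where $g_i$ is holomorphic and tends to $0$
uniformly on $\Delta$.

For every monic polynomial of degree $\beta_i$ with zeros in $\Delta$, the
functions $1/(t-x_b)$, $b\leq\beta_i$, form a basis of the holomorphic
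functions on $\Delta$ modulo that polynomial. Hence there are weights
$\ep_b\to0$ with
$$
\sum_b\frac{\lan\ep_b,\chal_i\ran}{t-x_b}\equiv g_i(t)\pmod{\tilde y_i}
\qquad\text{for all }i.
$$
So the zeros of the $\tilde y_i$ solve the Bethe Ansatz equations for the
points $z_a,x_b$ and the weights $\la_a,\ep_b$.

Apply Theorem~\ref{FFR} and Proposition~\ref{onshell} to these solutions.
Rescale the Bethe vectors and pass to a convergent subsequence. We get a
non-zero vector $\Psi$ of weight $\mu$ in
$\bigotimes_aM_{\la_a}\otimes\bigotimes_bM_0$. The Gaudin algebra acts on
it by $\tau$, and $Q_k\lead\Psi=y_k(z_0)\lead\Psi$. No $y_i$ vanishes at any
$z_a$ or $x_b$. So by Lemma~\ref{sep} the image of $\Psi$ in $S$ is
non-zero, and it spans the eigenline of $\tau$. Passing to this image
commutes with $\lead$ and with $Q_k$.
\end{proof}

\section{Positivity}\label{pos}

\subsection{Positivity of the alcove operators}

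\begin{thm}\label{positive}
Let all weights be dominant integral, $V=\bigotimes V_{\la_a}$, and all
$\ze_a>0$. Then each $Q_k$ preserves $K_0$, and its eigenvalues on $K_0$
are strictly positive.
\end{thm}

\begin{proof}
We use real logarithms, so each $Z^\xi$ is positive definite. Then
$B_{\al,j}^*=B_{\al,-j}$. Together with Proposition~\ref{Pi}(c) this
gives, for integral coweights $\eta$,
$$
T(A,A')^*=T(-A',-A),\qquad Z^\eta T(A,A')Z^{-\eta}=T(A+\eta,A'+\eta).
$$

{\em Step 1: the eigenvalues are non-negative.} Let $\eta=\com_k$,
$\xi=\eta/2$ and $X=T(0^-,\xi^-)Z^\xi$. We have
$$
Q_k\Pi_0=T(0^-,\eta^+)Z^\eta
=T(0^-,\xi^-)\,T(\xi^-,\xi^+)\,T(\xi^+,\eta^+)Z^\eta ,
$$
and $T(\xi^+,\eta^+)Z^\eta=Z^\eta T((-\xi)^+,0^+)=Z^\eta T(0^-,\xi^-)^*$.
Hence
\begin{equation}\label{square}
Q_k\Pi_0=X\,\Pi_\xi\,X^* .
\end{equation}
Since $\Pi_\xi\geq0$, the right hand side has the same image as
$X\Pi_\xi$. Thus
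\begin{equation}\label{image}
Q_kK_0=XK_\xi=\im T(0^-,\xi^+)=\Pi_0\bigl(\im T(0^+,\xi^+)\bigr)
\subset K_0 .
\end{equation}
If $\Pi_0v\neq0$ is an eigenvector of $Q_k$, its eigenvalue is
$\lan Q_k\Pi_0v,v\ran/\lan\Pi_0v,v\ran$. This is non-negative by
\eqref{square}.

{\em Step 2: if $\al_k$ has coefficient at most $2$ in the highest root,
then $Q_k$ is invertible on $K_0$.} In this case $\xi^-=\delta^-$ and
$0^+=\delta^+$, where $\delta$ is a small positive multiple of $\eta$. The
Levi subalgebra $\g_\delta$ commutes with $Z^{s\eta}$ for all $s$. So
$\Pi_0=T(0^-,\xi^-)\Pi_\delta$, and $Y=\Pi_\delta^{-1}Z^\xi$ is a positive
definite operator on $K_\delta$.

For $v\in K_0\subset K_\delta$ we get $Xv=\Pi_0Yv$. If this vanishes, then
$Yv$ is orthogonal to $K_0$, so $\lan Yv,v\ran=0$ and $v=0$. Thus $X$ is
injective on $K_0$. Since $K_0\subset K_\xi$, formula \eqref{image} gives
$Q_kK_0=K_0$.

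{\em Step 3: most walls are harmless.} For each alcove $A$ the operators
$Q^A_{\com_i}$ commute, because $Q^A_\eta Q^A_{\eta'}=Q^A_{\eta+\eta'}$. For
$q\in\C^\ell$ let $U^A_q$ be their joint generalized eigenspace. For
$A\leq A'$ we have
$$
Q^A_\eta\,T(A,A')=T(A,A'+\eta)Z^\eta=T(A,A')\,Q^{A'}_\eta ,
$$
so $T(A,A')$ maps $U_q^{A'}$ to $U_q^A$. Put $J=\{i\mid q_i=0\}$.

Suppose that $A\leq A'$ are separated by one wall $(\al,j)$, and that the
support of $\al$ is not contained in $J$. Choose $i\notin J$ with
$\lan\al,\com_i\ran\geq1$. Then $A'\leq A+\com_i$, so the image of
$T(A,A')$ contains that of $Q^A_{\com_i}$. The latter contains $U_q^A$,
since $q_i\neq0$. Hence $T(A,A'):U_q^{A'}\to U^A_q$ is onto.

{\em Step 4: conclusion.} Suppose that $K=K_0\cap U_q^{0^-}$ is non-zero
and that $J\neq\emptyset$. Every simple Lie algebra has a node to which
Step 2 applies. So $J$ is a proper subset of the Dynkin diagram, and none
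of its components has type $E_8$, $F_4$ or $G_2$. Therefore there is
$k\in J$ such that $\al_k$ has coefficient at most $1$ in every root
supported in $J$.

Take $\xi=\com_k/2$. The walls between $0^+$ and $\xi^+$ are the $(\al,j)$
with $1\leq j\leq\lan\al,\com_k\ran/2$. None of these roots is supported in
$J$. By Step 3 the image of $T(0^+,\xi^+)$ contains $U_q^{0^+}$. By
\eqref{image}, $Q_kK_0$ contains $\Pi_0U_q^{0^+}=K$. As $K$ is a
generalized eigenspace in $K_0$, this gives $Q_kK=K$. But $Q_k$ is
nilpotent on $K$, because $k\in J$. This is a contradiction.
\end{proof}

\begin{cor}\label{ypos}
Let $z_1<\ldots<z_N$ be real and $\tau\in\Op$. Then $y_k(x)>0$ for all $k$
and all $x\geq z_N$.
\end{cor}

\begin{proof}
Take $x$ as the distinguished point $z_0$, with weight $0$ if $x>z_N$. By
Theorems~\ref{FR} and \ref{formula} and Proposition~\ref{Pi}(b), $y_k(x)$
is an eigenvalue of $Q_k$ on $K_0$.
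\end{proof}

\subsection{Proof of Theorem 2}\label{tp}

Let $B_\pm$ be opposite Borel subgroups of $\LG$, and write
$p_{-1}=\sum_kF_k$ as a sum of Chevalley generators. Let $N_{\geq0}$ be
the semigroup generated by the $\exp(cF_k)$ with $c\geq0$. Let $N_{>0}$ be
the set of such products along a reduced word for $w_0$ with all $c>0$.
Lusztig \cite{L} proved that $N_{\geq0}$ is closed and that
$N_{>0}=N_{\geq0}\cap B_+w_0B_+$.

A curve $\phi:[a,b]\to\cB$ is {\em totally positive} if, after a
translation by an element of $\LG$, we have $\phi(b)=w_0B_+$ and
$\phi(t)=n(t)B_+$ for $t<b$, where
$$
n(a)=1,\qquad n(s)^{-1}n(t)\in N_{>0}\quad\text{for }a\leq s<t<b .
$$

\begin{proof}[Proof of Theorem 2]
Opers without monodromy and their maps $\phi_\tau$ do not depend on the
coordinate on $\pone$. Given $x\neq x'$ in $I$, choose a real M\"obius
transformation that sends $x'$ to $\infty$, and all marked points other
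than $x,x'$ to the left of $x$. If $x'$ was unmarked, give it the weight
$0$. Then Corollary~\ref{ypos} and \eqref{crit} show that $\phi_\tau(x)$
and $\phi_\tau(x')$ are in generic position.

For the second statement we may assume that $I=[z_N,+\infty]$. A gauge
transformation with values in the Cartan subgroup brings
$\pa_t+p_{-1}+\bu$ to the form
$$
\pa_t+\sum_k\psi_k(t)F_k,\qquad
\psi_k=\prod_i(t-z_i)^{\lan\la_i,\chal_k\ran}
\prod_jy_j^{-\lan\al_j,\chal_k\ran}.
$$
By Corollary~\ref{ypos} the $\psi_k$ are regular and non-negative on
$[z_N,\infty)$. In this gauge the oper reduction is $B_+$, and the
horizontal reduction $\phi_\tau(\infty)$ is $B_-$. So $\phi_\tau(t)=n(t)B_+$,
where $n'=n\sum_k\psi_kF_k$ and $n(z_N)=1$. For $s<t$ the element
$n(s)^{-1}n(t)$ is a limit of elements of $N_{\geq0}$, so it lies in
$N_{\geq0}$. By the first statement it lies in $B_+w_0B_+$, and hence in
$N_{>0}$.
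\end{proof}

\begin{remark}\label{sharp}
Let $\g={\mathfrak{sl}}_2$, $a=-1$ and $b=2+\sqrt3$, so that
$a^2+4ab+b^2=0$. Then $\phi(t)=\int(t-a)^2(t-b)^2t^{-3}dt$ is a rational
function. It defines an oper without monodromy, with weights $2,1,2,1$ at
$a,0,b,\infty$. Here $\phi(0)=\phi(\infty)$. So flags at real marked points
that are not consecutive may fail to be in generic position.
\end{remark}

\section{Completeness of the generalized Bethe Ansatz}\label{ba}

\subsection{Generalized Bethe vectors}

We recall the construction of \cite{FFR}, in the generality proposed in
\cite[Sect.~4.5]{F1} and \cite[Sect.~5.5]{F2}. Let
$$
\cF=\C[a_{\al,-n},a^*_{\al,1-n}]_{\al>0,\,n\geq1}
$$
be the Fock vertex algebra, with vacuum $|0\ran$. Each
$\bu\in\h^*((t))$ makes $\cF$ a Wakimoto module $W_\bu$ of critical level,
on which the center acts by the Miura transform of $\bu$. The current of
$X\in\g$ has the form
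$$
X(t)=Y(X_0,t)+\sum_k\lan\bu(t),\chal_k\ran\,Y(X_k,t),
$$
with $X_0,X_k\in\cF$ independent of $\bu$. We need three facts from
\cite{FFR}.
\begin{itemize}
\item $e_\al(t)=a_\al(t)+\sum_\ga P_{\al\ga}(a^*(t))\,a_\ga(t)$, where the
polynomials $P_{\al\ga}$ have no constant term.
\item If $\bu+\la/t$ is regular, then $\C[a^*_{\al,0}]$ is killed by
$t\g[[t]]$ and is the contragredient Verma module $M_\la^*$.
\item If $\bu-\al_k/t$ is regular and its value at $0$ is orthogonal to
$\chal_k$, then the screening vector $e^R_{k,-1}|0\ran$ is
$\g[[t]]$--invariant. This vector is independent of $\bu$, has conformal
degree $1$, and is linear in the $a_{\al,-1}$.
\end{itemize}
The condition in the last item is the equation \eqref{bae}. The next
lemma extends it to poles of any type.

\begin{lem}\label{exist}
Let $\tau\in\Op$, and let $x\neq z_1,\ldots,z_N$ be a pole of $\bu$. Then
the Wakimoto module attached to the expansion of $\bu$ at $x$ contains a
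non-zero $\g[[t]]$--invariant vector.
\end{lem}

\begin{proof}
Let $x=0$. Choose a holomorphic arc $p(s)$ with $p(0)=\phi_\tau(\infty)$
and $p(s)\in\cB_\tau$ for $s\neq0$. After replacing $s$ by a power, the
poles $w_1,\ldots,w_r$ of $\bu^{p(s)}$ that tend to $0$ are holomorphic in
$s$. Let $G_j$ be the screening vector at $w_j$, and put
$$
G(s)=Y(G_1,w_1)\cdots Y(G_r,w_r)|0\ran .
$$
Its component of conformal degree $d$ is a homogeneous rational function
of the $w_j$ of degree $d-r$. The poles lie on the diagonals, and their
order is bounded independently of $d$. Hence $G(s)\in\cF((s))$. It is
non-zero, because its part of top degree in the $a_{\al,-n}$ is a product
of non-zero series.

For $n\geq0$ apply $\oint t^nX(t)\,dt$ to $G(s)$, where $X(t)$ is formed
with $\bu^{p(s)}$ and the contour is a small fixed circle around $0$. By
the residue theorem and associativity, the result is a sum of $r$ terms.
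In the $j$th of them $G_j$ is replaced by $(X\otimes t^n)G_j$, computed in
the Wakimoto module at $w_j$. All these terms vanish by \eqref{bae}.

On the circle, $\bu^{p(s)}$ expands to an element of $\h^*((t))[[s]]$ with
constant term $\bu$. So the lowest non-zero coefficient of $G(s)$ is
invariant in $W_\bu$.
\end{proof}

Suppose now that $\phi_\tau(\infty)$ satisfies (1). Let $w_j$ be the poles
of $\bu$ other than the $z_i$. Choose any non-zero invariant vector $G_j$
at each $w_j$. The correlation function
\begin{equation}\label{gbv}
R_1\otimes\ldots\otimes R_N\ \longmapsto\
\Bigl\lan0\Big|\prod_iY(R_i,z_i)\prod_jY(G_j,w_j)\Big|0\Bigr\ran,
\qquad R_i\in M^*_{\la_i},
\end{equation}
is a vector $\Psi_\tau$ of weight $\mu$ in $\bigotimes M_{\la_i}$.

The algebra $\cA$ acts on $\Psi_\tau$ by $\tau$. This is the argument of
\cite[Theorem~3]{FFR}, which uses only the invariance of the $G_j$. A
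central field inserted at a point $t$ is, on the one hand, a scalar given
by the Miura transform of $\bu$. On the other hand, the currents are
regular at the $w_j$ and vanish at $\infty$, so the Ward identities turn
this field into the corresponding Gaudin operator.

The {\em generalized Bethe vector} of $\tau$ is the image of $\Psi_\tau$ in
$\bigotimes V_{\la_i}$.

\begin{prop}\label{nonzero}
If $\phi_\tau(\infty)$ satisfies {\rm(1)}, then for every choice of the
$G_j$ the generalized Bethe vector is a non-zero element of $S$.
\end{prop}

\begin{proof}
Let $\bar G_j$ be the part of $G_j$ of top degree in the $a_{\al,-n}$. It
is killed by the operators induced by the $e_{\al,n}$, $n\geq0$, on the
associated graded space for this degree. Such an operator is
$\pa/\pa a^*_{\al,-n}$ plus terms that do not lower the degree in the
$a^*$. So the part of $\bar G_j$ of lowest degree in the $a^*$ is killed by
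all $\pa/\pa a^*_{\al,-n}$. Hence $g_j=\bar G_j|_{a^*=0}$ is a non-zero
polynomial.

By Wick's formula, \eqref{gbv} is a differential operator with constant
coefficients in the variables of the $R_i$, evaluated at the origin. Its
part of order $\sum_j\deg g_j$ is obtained from $\prod_jg_j$ by the
substitution
$$
a_{\al,-n}\ \longmapsto\ \pm\sum_i\frac{\pa^{(i)}_\al}{(z_i-w_j)^n}
$$
in the $j$th factor. Suppose that the number of points $z_i$ is at least
the largest $n$ that occurs. Then for each $j$ these linear forms are
independent, by Vandermonde's determinant. So each factor is non-zero,
and $\Psi_\tau\neq0$.

We can always arrange this by adding points of weight $0$ away from the
$w_j$. This changes neither $\bu$ nor the $G_j$. It does not change the
generalized Bethe vector either, since the projection $M_0\to V_0$ amounts
to taking $R_i=1$. Now Lemma~\ref{sep}, applied to the enlarged set of
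points, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Put
$$
D(z_1,\ldots,z_N)=\prod_{i=1}^N\prod_{k=1}^\ell
\det\bigl(\by_k(z_i)|_S\bigr).
$$
Each factor is a regular function of the distinct points $z_1,\ldots,z_N$,
given explicitly by Theorem~\ref{formula}. By Corollary~\ref{ypos} the
factors with index $i$ are positive when all points are real and $z_i$ is
the largest. So $D$ is not identically zero.

By Theorem~\ref{FR} and \eqref{crit}, $D\neq0$ if and only if
$\phi_\tau(\infty)$ satisfies (1) for all $\tau\in\Op$.
Proposition~\ref{nonzero} then gives a non-zero eigenvector for every
point of the spectrum. For generic $z_i$ the spectrum is simple, so these
vectors form a basis. If $N=2$, an affine change of coordinate makes the
two points real, in either order. So in this case $D$ has no zeros and
the spectrum is always simple.
\end{proof}

\subsection{Which Schubert cells contain solutions}

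By \cite[Theorem~2]{F1}, the solutions of \eqref{bae} that belong to $\tau$
and have weight $\si\cdot\mu$ form the open subset $C_\si\cap\cB_\tau$ of
$C_\si$, which may be empty. We now decide when it is. Put
$\si_x=\si_x(\phi_\tau(\infty))$. These elements are read off from the
residues of $\bu$, and almost all of them equal $1$. Below, $\leq$ is the
Bruhat order.

\begin{thm}\label{cells}
The set $C_\si\cap\cB_\tau$ is non-empty if and only if
\begin{itemize}
\item[(a)] $\si_{z_i}^{-1}\leq\si$ for $i=1,\ldots,N$, and
\item[(b)] for every other pole $x$ of $\bu$ there is $\si'\leq\si$ with
$l(\si'\si_x)\leq1$.
\end{itemize}
If $D(z_1,\ldots,z_N)\neq0$, then {\rm(a)} holds for all $\si$ and $\tau$.
\end{thm}

\begin{proof}
When $p$ moves along a line of type $k$ in $\cB$, the function $\bu^p$
changes by multiples of $\al_k$ \cite[Sect.~3.3]{F1}. So the two values
that $\si_x(p)$ takes on this line differ by left multiplication by $s_k$.
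The same is true of the index of the cell containing $p$.

Let $\si=s_{k_r}\cdots s_{k_1}$ be reduced. The closure of $C_\si$ consists
of the flags reached from $\phi_\tau(\infty)$ by moving successively along
lines of types $k_1,\ldots,k_r$. Hence the values of $\si_x(p)$ on this
closure are exactly the $\si'\si_x$ with $\si'\leq\si$. So (a) and (b) are
necessary.

Conversely, assume (a) and (b). The conditions $\si_x(p)=1$ and
$l(\si_x(p))\leq1$ are open in $p$. So the finitely many conditions that
(1) and (2) impose at the $z_i$ and at the poles of $\bu$ hold on a dense
open subset of $C_\si$. For every remaining $x$ the flag $\phi_\tau(x)$ is
opposite to $\phi_\tau(\infty)$. Opposite Schubert cells meet
transversally, so the locus $l(\si_x(p))\geq2$ has codimension at least two
in $C_\si$. The union of these loci over $x$ is therefore not dense, and
$C_\si$ meets $\cB_\tau$.

The last statement follows from Theorem 1.
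\end{proof}

\begin{remark}
The description of Bethe solutions by flags is extended in \cite{F1} to
Kac--Moody algebras. We have not proved Theorem 1 in that generality. The
proof of Theorem~\ref{positive} uses the highest root, and we do not know
whether Corollary~\ref{ypos} holds outside finite type.
\end{remark}

\end{document}
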